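\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Transverse instability in generalized KP-II equations]
{Transverse instability for periodic waves of generalized KP-II equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

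\keywords{transverse instability, periodic traveling waves, KP-II equation, finite-gap potentials}

\begin{abstract}
We consider KP-II equations with an arbitrary smooth nonlinearity, and with either polynomial dispersion or fractional dispersion $|D|^\al$, $\al>1$. We show that the cnoidal waves of the integrable KP-II equation are the only nonlinear periodic line waves in this class that are transversely spectrally stable. Every other one, whatever its amplitude, is spectrally and nonlinearly unstable for all transverse wave numbers outside a discrete set. For the KdV dispersion, the proof recovers the Lax operator from the stability problem and shows that stability closes all but finitely many of its spectral gaps.
\end{abstract}

\maketitle

\section{Introduction and Statements of main results}

A traveling wave of a one-dimensional dispersive equation also solves the two-dimensional extensions of that equation, and one asks whether it survives perturbations that depend on the second variable. Kadomtsev and Petviashvili \cite{KP} found that for the KdV soliton the answer depends on the sign of the dispersion: the soliton is unstable in KP-I and stable in KP-II. Both statements are now theorems about the nonlinear equations \cite{RT,MT}.

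For periodic waves, Hakkaev, Stanislavova and Stefanov \cite{HSS} showed that the cnoidal and the dnoidal waves are spectrally unstable in the quadratic and the cubic KP-I equation respectively. In KP-II, on the other hand, the cnoidal waves are spectrally stable. This was found by Kuznetsov, Spector and Fal'kovich \cite{KSF} and Spektor \cite{Sp} by inverse scattering methods, and proved by Haragus, Li and Pelinovsky \cite{HLP} by means of a commuting operator. These arguments rely on integrability. They do not tell whether the stability is due to the sign of the dispersion or to integrability itself.

For the non-integrable equations with the KP-II sign, the results that we know concern limiting regimes. Johnson and Zumbrun \cite{JZ} found an index that detects instability under long transverse waves. It shows that the cnoidal waves of the modified KdV equation are unstable for the KP-II sign, and it gives no conclusion for the dnoidal waves. Waves of small amplitude were studied by Haragus \cite{H} for the KP equation itself, and by Bhavna, Kumar and Pandey \cite{BKP} for general dispersion.

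In this paper we decide the question for all smooth nonlinearities, all amplitudes and a large class of dispersions. The answer is that stability is due to integrability. A single stable nonlinear periodic wave forces the equation to coincide with the integrable KP-II equation on the range of that wave.

\subsection{Generalized KP-II equations}
Let $D=-i\p_x$ and consider
\begin{equation}\label{kp}
\big(u_t-M(D)u_x+f(u)_x\big)_x+u_{yy}=0,
\end{equation}
where $f\in C^\infty(\R)$ is real. We assume one of the following.
\begin{itemize}
\item[(P)] $M$ is a real even polynomial of degree $\al\ge2$ with positive leading coefficient.
\item[(F)] $M(\xi)$ is a positive multiple of $|\xi|^\al$, where $\al>1$ is not an even integer.
\end{itemize}
The choice $M(\xi)=\xi^2$ gives $(u_t+u_{xxx}+f(u)_x)_x+u_{yy}=0$, which is the KP-II equation when $f$ is quadratic.

By a {\it periodic wave} we mean a real, smooth, nonconstant, periodic solution $u=\vp(x-ct)$ of \eqref{kp}. We may rescale the variables and move the constant term of $M$ into $f$. We therefore assume that $\vp$ has period $2\pi$, that $M(0)=0$, and that $M$ has leading coefficient $1$. The profile satisfies
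\begin{equation}\label{profile}
(M(D)-V)\vp'=0,\qquad V:=f'(\vp)-c .
\end{equation}
In the moving frame, the linearized equation is
$$
\big(v_t+((V-M(D))v)_x\big)_x+v_{yy}=0 .
$$
By this equation, a Bloch mode with transverse wave number $k\ne0$ is the $x$-derivative of a Bloch function. We thus write
$$
v=e^{\la t+iky}w'(x),\qquad w(x+2\pi)=e^{2\pi i\xi}w(x),\qquad \xi\in\R .
$$
With $\la=-i\Omega$ and $\ka=k^2$, the eigenvalue problem becomes
\begin{equation}\label{evp}
\cT w:=\big(D(M(D)-V)D+\Omega D-\ka\big)w=0 .
\end{equation}

\begin{definition}
The wave $\vp$ is spectrally unstable at $k>0$ if, for some $\xi\in\R$ and some $\la$ with $\Re\la>0$, the problem \eqref{evp} has a smooth solution $w\neq0$. Otherwise it is spectrally stable at $k$.
\end{definition}

If $f$ is affine on the range of $\vp$, then $V$ is constant and $\vp$ is trivially stable. We call $\vp$ {\it nonlinear} if $f$ is not affine on its range.

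\subsection{Main Results}

\begin{theorem}[only the cnoidal waves of KP-II are stable]\label{main}
Assume (P) or (F), and let $\vp$ be a nonlinear periodic wave of \eqref{kp}.
\begin{itemize}
\item[(i)] If $\al=2$ and $f$ is a quadratic polynomial on the range of $\vp$, then $\vp$ is spectrally stable at every $k>0$.
\item[(ii)] In every other case, $\vp$ is spectrally unstable at every $k>0$ outside a set with no accumulation point in $(0,\infty)$. In case (P) this set does not accumulate at $0$ either. Moreover, for all but countably many $k>0$ there is a sequence of unstable eigenvalues with $|\Im\la|\to\infty$.
\end{itemize}
\end{theorem}

Part (i) is the known stability theorem for cnoidal waves. Part (ii) is the new result. The instability persists in the nonlinear equation.

\begin{theorem}[nonlinear instability]\label{nonlin}
In case (ii) of Theorem \ref{main}, the following holds for every $k>0$ outside a set with no accumulation point in $(0,\infty)$. There are an integer $N\ge1$ and numbers $\si,\eta>0$ such that, for every $s\geq0$ and $0<\ve<1$, equation \eqref{kp} has a smooth solution $u$ on
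$$
[0,T]\times(\R/2\pi N\Z)\times(\R/2\pi k^{-1}\Z),\qquad T\le\si^{-1}|\log\ve|+C_s,
$$
with
$$
\|u(0)-\vp\|_{H^s}\le\ve,\qquad \inf_{h=h(x)}\|u(T)-h\|_{L^2}\ge\eta .
$$
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item The theorems apply to all periodic waves for $f(u)=\pm u^p$, $p=3,4,\dots$. These include the dnoidal and snoidal waves considered in \cite{HSS}, now with the KP-II sign. They also apply to the Gardner nonlinearity $u^2+\gamma u^3$ for any $\gamma\ne0$, however small, and to the fifth order and the fractional KP-II equations.
\item Neither an explicit formula for $\vp$ nor any information on the Morse index of $M(D)-V$ is used.
\item One cannot always take $N=1$, that is $\xi=0$. See Section \ref{sec:same}.
\item We give no uniform lower bound for the growth rate, which may be very small. Dispersions of order $\al\le1$ are not covered.
\end{itemize}

\subsection{General instability criteria}
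The instability comes from collisions of eigenvalues of opposite Krein signature, as in the work of McLean \cite{Mc} and MacKay and Saffman \cite{MS} on water waves. We use this standard mechanism in the following form.

\begin{lemma}\label{crit}
Let $\gamma\in\C\setminus\{0\}$. Let $E(z)$ be a $2\times2$ matrix, holomorphic for $|z|<2|\gamma|$, whose entries are at most $|z|/100$ in modulus. Then
$$
\det\left[\begin{pmatrix}-z&\bar\gamma\\ \gamma&z\end{pmatrix}+E(z)\right]
$$
has an isolated zero with $\Im z>|\gamma|/2$.
\end{lemma}

\begin{proof}
On the circle $|z-i|\gamma||=|\gamma|/2$ we have $|z^2+|\gamma|^2|\ge\frac34|\gamma|^2$, while the determinant differs from $-z^2-|\gamma|^2$ by less than $|\gamma|^2/10$. Apply Rouch\'e's theorem.
\end{proof}

For each large $n$, the Fourier modes $\xi<0$ and $\xi+n$ collide along a curve parametrized by $\xi$, with a coupling coefficient $b_n(\xi)$. The difficulty is to show that $b_n\not\equiv0$. For small Stokes waves, the corresponding coefficients are computed by expansion in the amplitude \cite{BCMV,BMR,JRSY}. Here there is no small amplitude, and for cnoidal waves the coefficients do vanish.

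We instead continue the curve analytically to $\xi=\infty$, far outside the region where it has a meaning for stability. If $\al\ne2$, then $b_n$ tends to the $n$-th Fourier coefficient of $V$. If $\al=2$, the problem tends to Hill's equation for
$$
\cL=-\p_x^2-\tfrac16V,
$$
which is the Lax operator of KdV, and $b_n\equiv0$ forces the $n$-th gap of $\cL$ to close. A stable wave therefore gives a finite-gap potential. A further term of the expansion at infinity then shows that this potential is cnoidal. The principle that resonant coefficients vanish only for integrable equations is due to Zakharov and Schulman \cite{ZS}, in the setting of formal small-amplitude expansions.

The paper is organized as follows. In Section \ref{sec:curves} we construct the resonance curves, and in Section \ref{sec:inf} we study them at infinity. Theorems \ref{main} and \ref{nonlin} are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}. Section \ref{sec:same} contains an example about perturbations with the period of the wave.

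\section{Construction of the resonance curves}\label{sec:curves}

In this section $n$ is a large integer, and implicit constants depend only on $M$ and $V$. Put $p(\xi)=\xi^2M(\xi)$, $\be=\al+2$ and $\xi_j=\xi+j$. For $w=\sum_j w_je^{i\xi_jx}$, equation \eqref{evp} reads
\begin{equation}\label{four}
d_jw_j=\xi_j\sum_{l\in\Z}\hat V(j-l)\,\xi_lw_l,\qquad d_j:=p_j(\xi)+\Omega\xi_j-\ka,
\end{equation}
where $p_j(\xi)=p(\xi_j)$.

\subsection{The unperturbed symbol}
We continue each $p_j$ analytically from the interval $-1<\xi<0$ to a set $\Sigma$. In case (P), let $\Sigma=[-\frac12,\infty)$. In case (F), the continuation to $\Im\xi\ge0$ is
$$
p_j=\xi_j^\be\quad(j\ge1),\qquad p_j=\om\,\xi_j^\be\quad(j\le0),\qquad \om:=e^{-i\pi\be}\neq1,
$$
with arguments taken in $[0,\pi]$. In this case let
$$
\Sigma=\{0<|\xi|\le\tfrac12,\ \Im\xi\ge0\}\cup\{\xi\ne0:\ \de/2\le\arg\xi\le\de\},
$$
where $\de>0$ is small and depends only on $\al$. In both cases $\Sigma$ is connected, unbounded and contains $[-\frac12,0)$. Set
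$$
P_j=p_j-\Big(1-\frac jn\Big)p_0-\frac jn\,p_n,\qquad \mu_j=\min(|j|,|j-n|),\qquad \rho=n+|\xi| .
$$

\begin{lemma}\label{symbol}
There is $c_0>0$ such that, for large $n$, all $\xi\in\Sigma$ and all $j\in\Z$,
$$
|P_j|\ge\Lambda\,\mu_j(\rho+|j|)^2,\qquad
\Lambda:=\begin{cases}c_0\,n\rho^{\al-2}&\text{in case (P)},\\ c_0\,\rho^{\al-1}&\text{in case (F)}.\end{cases}
$$
\end{lemma}

Note that $\Lambda\ge c_0n^{\al-1}$ in both cases, and that $\Lambda\to\infty$ as $\xi\to\infty$ unless $\al=2$.

\begin{proof}
We use the inequality $|j(j-n)|\ge\mu_j(n+|j|)/3$ and the formula for the second divided difference,
$$
F[\xi,\xi_n,\xi_j]=\iint_{t_1,t_2\ge0,\ t_1+t_2\le1}F''(\xi+t_1n+t_2j)\,dt_1dt_2 .
$$

{\it Case (P).} Here $P_j=j(j-n)\,p[\xi,\xi_n,\xi_j]$. By the integral formula, the leading term of $p$ contributes a positive definite form of degree $\al$ in $(\xi,\xi_n,\xi_j)$. The other terms have lower degree. Hence $p[\xi,\xi_n,\xi_j]\gtrsim(\rho+|j|)^\al$ for large $n$, and the claim follows.

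{\it Case (F), $j\le-1$.} Write $P_j=|j|S$, where $S=(p_j-p_0)/|j|+(p_n-p_0)/n$. At a real point $\xi\ge0$ we have $S=S_1-\om S_2$ with
$$
S_1=\frac{(\xi+n)^\be}n+\frac{(|j|-\xi)_+^\be}{|j|},\qquad
S_2=\frac{\xi^\be}n+\frac{\xi^\be-(\xi-|j|)_+^\be}{|j|}\ge0 .
$$
Since $|\om|=1$ and $\om\ne1$, at such points
$$
|S|\gtrsim S_1\gtrsim Y:=\rho^\be/n+(\rho+|j|)^{\al+1}.
$$
In the closed upper half-plane, $|\p_\xi S|\lesssim(\rho+|j|)^\al+\rho^{\al+1}/n\le Y/\rho$. Each $\xi\in\Sigma$ lies within distance $1+\de\rho$ of the real point $|\xi|$. So $|S|\gtrsim Y$ on $\Sigma$ when $\de$ is small and $n$ is large, and the claim follows.

{\it Case (F), $j\ge1$.} Let $R$ be the divided difference of $z^\be$ at $\xi,\xi_n,\xi_j$. Then
$$
P_j=(j-n)\Big(jR-(1-\om)\frac{\xi^\be}n\Big).
$$
In the sector, the integral formula gives $|R|\asymp(\rho+j)^\al$ and $0\le\arg R\le\al\arg\xi$. Let $\theta_0=\arg(1-\om)\in(-\frac\pi2,\frac\pi2)$. The arguments of $(1-\om)\xi^\be$ and $R$ differ by a number in $[\theta_0+\de,\theta_0+\be\de]$. For small $\de$, this interval lies in $(-\pi,\pi)$ and omits $0$. Hence the two terms cannot cancel, and
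\begin{equation}\label{Pj}
|P_j|\gtrsim|j-n|\Big(j(\rho+j)^\al+\frac{|\xi|^\be}n\Big)
\gtrsim\mu_j\Big((n+j)(\rho+j)^\al+\frac{|\xi|^\be}n\Big).
\end{equation}
In the half-disc, $R$ differs by $O((n+j)^{\al-1})$ from its value at $\xi=0$, and $\xi^\be/n=O(1/n)$. So \eqref{Pj} holds there too. Finally, the last bracket in \eqref{Pj} is $\gtrsim(\rho+j)^{\al+1}$: use its first term if $|\xi|\le n+j$, and its second term otherwise.
\end{proof}

\subsection{Reduction to two Fourier modes}
We perform a Lyapunov--Schmidt reduction of the kind used for the gaps of Hill's operator in \cite{Po}. Let $B=\|V\|_\infty+1$. In place of $(\Omega,\ka)$ we use the parameters $a=(a_0,a_n)\in\C^2$ defined by
$$
d_0=\xi_n^2a_0,\qquad d_n=\xi_n^2a_n .
$$
Then
\begin{equation}\label{dj}
d_j=P_j+\xi_n^2\Big(\Big(1-\frac jn\Big)a_0+\frac jn\,a_n\Big).
\end{equation}
Suppose $|a_0|,|a_n|\le4B$ and $j\ne0,n$. The second term in \eqref{dj} is then at most $12B\rho^2\mu_j$ in modulus. By Lemma \ref{symbol}, for large $n$,
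$$
g_j:=\xi_j^2/d_j\qquad\text{satisfies}\qquad|g_j|\le2/\Lambda .
$$
Put $g_0=g_n=0$ and $\cG=\operatorname{diag}(g_j)$, and let $V$ act on $\ell^2(\Z)$ by convolution with $\hat V$. Define
\begin{equation}\label{W}
W=V(1-\cG V)^{-1}=\sum_{s\ge1}V(\cG V)^{s-1},\qquad\text{so that}\qquad\|W-V\|\lesssim1/\Lambda .
\end{equation}
In particular $\|W\|\le B$. The operator $W$ is holomorphic in $a$. It is also holomorphic in $\xi$ near each point of $\Sigma$, because for fixed $n$ we have $g_j=O(|j|^{-\al})$ locally uniformly. It is self-adjoint when $\xi$, $a$ and the $p_j$ are real.

Given $(w_0,w_n)$, let $v^0\in\ell^2$ have the entries $\xi_0w_0$ and $\xi_nw_n$ in the places $0$ and $n$, and zero elsewhere. Put $v=(1-\cG V)^{-1}v^0$, and $w_j=\xi_j(Vv)_j/d_j$ for $j\neq0,n$. Then $v_j=\xi_jw_j$ for all $j$, and \eqref{four} holds for $j\ne0,n$. The two remaining equations say that $(w_0,w_n)$ is a null vector of
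$$
\cN=\begin{pmatrix}d_0-\xi_0^2W_{00}&-\xi_0\xi_nW_{0n}\\ -\xi_0\xi_nW_{n0}&d_n-\xi_n^2W_{nn}\end{pmatrix}.
$$
The sequence $w_j$ decays faster than any power, since $v=v^0+\cG Vv$ and $\cG$ gains $\al$ derivatives.

The diagonal of $\cN$ vanishes exactly when
$$
a_0=\xi_0^2\,\xi_n^{-2}\,W_{00}(\xi,a),\qquad a_n=W_{nn}(\xi,a).
$$
On $\Sigma$ we have $|\xi_0|\le|\xi_n|$. So the right side maps the polydisc of radius $2B$ into the polydisc of radius $B$. By \eqref{W} and Cauchy's estimate it is a contraction there. Its fixed point $a(\xi)$ is holomorphic near $\Sigma$. It is real on $[-\frac12,0)$, and on all of $\Sigma$ in case (P). Let $\Omega_n(\xi)$, $\ka_n(\xi)$ be the corresponding parameters. They form the {\it $n$-th resonance curve}, and its {\it coupling coefficient} is
$$
b_n(\xi):=W_{n0}(\xi,a(\xi)).
$$

\begin{proposition}\label{unst}
Let $n$ be large and $b_n\not\equiv0$. There is a set $Z_n\subset(0,\infty)$, finite in case (P) and accumulating at most at $0$ in case (F), with the following property. If $0<k^2\le n^{\al+1}/3$ and $k\notin Z_n$, then \eqref{evp} has a nonzero solution with $\xi$ rational, $\Re\la>0$ and $|\Im\la|\asymp n^{\al+1}$.
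\end{proposition}

\begin{proof}
Let $-\frac12\le\xi<0$. On the resonance curve, uniformly in $\xi$ as $n\to\infty$,
\begin{gather*}
\Omega_n=-\frac{p_n-p_0-d_n+d_0}n=-n^{\al+1}(1+o(1)),\\
\ka_n=\Omega_n\xi+p_0-\xi^2W_{00}=|\xi|\,n^{\al+1}(1+o(1)).
\end{gather*}
Thus $\ka_n$ takes every value in $(0,n^{\al+1}/3]$. Let $Z_n$ consist of the numbers $\sqrt{\ka_n(\xi)}$ with $\xi\in[-\frac12,0)$ and $b_n(\xi)=0$. It has the stated form, because $b_n$ is holomorphic near the connected set $\Sigma$, which contains $0$ in case (P).

Now fix $\xi$ with $\ka_n(\xi)=k^2$ and $b_n(\xi)\ne0$. Put $\gamma=|\xi_0\xi_n|^{1/2}b_n(\xi)$, so that $0<|\gamma|\le B\sqrt n$. Keep $\ka=k^2$ and take $\Omega=\Omega_n+z$ with $|z|<2|\gamma|$. This changes $d_j$ by $z\xi_j$. It therefore changes $a$ by $O(|z|/n)$, and $W$ by $O(|z|/(n\Lambda))$. Multiply $\cN$ on both sides by $\operatorname{diag}(|\xi_0|^{-1/2},|\xi_n|^{-1/2})$. Since $\xi_0<0<\xi_n$, the result is
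$$
\begin{pmatrix}-z&\bar\gamma\\ \gamma&z\end{pmatrix}+O(|z|/\Lambda).
$$
By Lemma \ref{crit}, $\det\cN$ has an isolated zero with $\Re\la=\Im\Omega>0$. By Hurwitz's theorem, this zero persists when $\xi$ is moved to a nearby rational number while $\ka$ is kept fixed.
\end{proof}

\section{Spectral properties of the operator $\cT$ at infinity}\label{sec:inf}

We now fix $n$, let $\xi\to\infty$ in $\Sigma$, and draw the consequences of $b_n\equiv0$. In the limiting arguments, constants may depend on $n$.

\subsection{The case $\al\ne2$}

\begin{proposition}\label{not2}
If $\al\ne2$ and $b_n\equiv0$ for all large $n$, then $V$ is constant.
\end{proposition}

\begin{proof}
Since $\Lambda\to\infty$, formula \eqref{W} gives $b_n(\xi)\to\hat V(n)$. Hence $V$ is a trigonometric polynomial. Suppose that its degree is $K\ge1$, and take $n=rK$ with $r$ large. As in the classical computation for Hill's equation \cite{LK}, we isolate the contribution of the highest harmonic.

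Fix $j\ne0,n$. In case (P), $P_j/\xi^\al$ tends to $j(j-n)\be(\be-1)/2$. In case (F), $P_j/\xi^\be$ tends to $(1-\om)(1-j/n)$ if $j\ge1$, and to $(\om-1)j/n$ if $j\le-1$. These limits are nonzero. By \eqref{dj}, $|g_j|\asymp|\xi|^{-\nu}$, where $\nu=\al-2>0$ in case (P) and $\nu=\al$ in case (F).

The $(n,0)$ entry of the $s$-th term in \eqref{W} is a finite sum over paths from $0$ to $n$ with $s$ steps, each of length at most $K$. It vanishes for $s<r$. For $s=r$ it equals
$$
\hat V(K)^r\,g_K\,g_{2K}\cdots g_{(r-1)K},
$$
whose modulus is $\asymp|\xi|^{-(r-1)\nu}$. Each later term is $O(|\xi|^{-r\nu})$. The tail $s\ge s_0$ is $O(\Lambda^{1-s_0})$, which is also $O(|\xi|^{-r\nu})$ when $s_0$ is large. So $b_n(\xi)\ne0$ for large $\xi$, a contradiction.
\end{proof}

\subsection{The case $\al=2$ and the operator $\cL$}
Now $M(\xi)=\xi^2$. Put $q=-V/6$, so that $\cL=D^2+q$. All integrals below are over $[0,2\pi]$.

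\begin{proposition}\label{gap}
Let $\al=2$, let $n$ be large, and assume that $b_n\equiv0$. Then the $n$-th spectral gap of $\cL$ is closed. Let $e$ be the corresponding double eigenvalue. Every complex solution of $\cL\psi=e\psi$ with $\int\psi^2=0$ satisfies
\begin{equation}\label{ident}
\int(4q''-7q^2-4eq)\,\psi^2\,dx=0 .
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1: the gap is closed.} For every $\xi>0$, the Hermitian matrix $\cN$ vanishes on the resonance curve. So $\cT$ has two independent null functions there. Put $\theta=\xi+n/2$, $\ve=1/\theta$ and $w=e^{i\theta x}u$, so that $u(x+2\pi)=(-1)^nu(x)$. Then $\theta^{-2}\cT$ becomes the symmetric operator
$$
A_\ve=6D^2+4\ve D^3+\ve^2D^4+6(1+\ve D)\,q\,(1+\ve D)+\tau D-E,
$$
where $\tau$ and $E$ are real and depend on $\ve$. Compare this with \eqref{dj}, using $P_j/\theta^2\to6j(j-n)$ and $|a_0|,|a_n|\le B$. It follows that along a sequence $\ve\to0$,
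$$
\tau\to\tau_0,\qquad E\to6e,\qquad |\tau_0|\le2B/n,\qquad |e-n^2/4|\le B .
$$

We have $6D^2+4\ve D^3+\ve^2D^4=D^2(2+(2+\ve D)^2)\ge2D^2$. So the relation $\langle A_\ve u,u\rangle=0$ bounds the $L^2$-normalized null functions in $H^1$. Along a subsequence, an orthonormal pair of them converges in $L^2$ to an orthonormal pair of solutions of
$$
\big(6(\cL-e)+\tau_0D\big)u=0,\qquad u(x+2\pi)=(-1)^nu(x).
$$
The Wronskian of this pair is $2\pi$-periodic, and it is a nonzero multiple of $\exp(-i\tau_0x/6)$. Hence $\tau_0=0$. Thus $L:=\cL-e$ has a two-dimensional kernel $\mathcal K$. For large $n$, the only periodic or antiperiodic eigenvalues within distance $B$ of $n^2/4$ are the ends of the $n$-th gap. So this gap is closed.

{\it Step 2: the second order condition.} Let $\bar q$ be the mean of $q$, let $\tilde q=q-\bar q$, and let $Q$ be a periodic primitive of $\tilde q$. Write
\begin{gather*}
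A_\ve=6L+\ve A_1+\ve^2A_2+\tau'D-E',\\
A_1=4D^3+6(Dq+qD)-(4e+8\bar q)D,\qquad A_2=D^4+6DqD .
\end{gather*}
The numbers $\tau'=\tau+\ve(4e+8\bar q)$ and $E'=E-6e$ tend to zero. For $\psi\in\mathcal K$ put $\chi=\psi'-2Q\psi$. From $\psi''=(q-e)\psi$ we get
\begin{equation}\label{alg}
\begin{gathered}
L\psi'=-q'\psi,\qquad L(Q\psi)=-q'\psi-2\tilde q\psi',\\
A_1\psi=-2i(q'\psi+4\tilde q\psi')=-2iL\chi .
\end{gathered}
\end{equation}
With $\zeta=\ve^2+|\tau'|+|E'|$, it follows that
$$
A_\ve\Big(\psi+\frac{i\ve}3\chi\Big)=\ve^2\Big(A_2\psi+\frac i3A_1\chi\Big)+(\tau'D-E')\psi+O(\ve\zeta)\quad\text{in }L^2 .
$$
The left side is orthogonal to the null functions of $A_\ve$, and a pair of these converges to a basis of $\mathcal K$. So, with $\Pi$ the orthogonal projection onto $\mathcal K$,
\begin{equation}\label{second}
\ve^2\,\Pi\Big(A_2\psi+\frac i3A_1\chi\Big)+\Pi(\tau'D-E')\psi=o(\zeta).
\end{equation}

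In a real orthonormal basis $\psi_1,\psi_2$ of $\mathcal K$, the matrix of $\Pi D\Pi$ has zero diagonal. It is not the zero matrix, because $\int\psi_1\psi_2'$ is $\pi$ times the Wronskian. Thus $\Pi D\Pi$ and $\Pi$ are linearly independent, and \eqref{second} gives $\zeta=O(\ve^2)$.

Now assume $\int\psi^2=0$, and take the scalar product of \eqref{second} with $\bar\psi\in\mathcal K$. The terms with $\tau'$ and $E'$ drop out. Since $\int\psi A_1\chi=-\int\chi A_1\psi$, we obtain from \eqref{alg}
\begin{equation}\label{cond}
\int\psi A_2\psi-\frac23\int\chi L\chi=0 .
\end{equation}

{\it Step 3: evaluation.} We have $\psi'^2=\frac12(\psi^2)''-(q-e)\psi^2$. Hence, for smooth periodic $h$,
$$
\int h\psi'^2=\int\Big(\frac12h''-(q-e)h\Big)\psi^2 .
$$
Together with \eqref{alg}, this gives
\begin{gather*}
\int\psi A_2\psi=\int\big((q-e)^2+3q''-6(q-e)q\big)\psi^2,\qquad
\int\psi'L\psi'=\frac12\int q''\psi^2,\\
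\int\psi'L(Q\psi)=\int\Big(-\frac12q''+2(q-e)\tilde q\Big)\psi^2,\qquad
\int Q\psi\,L(Q\psi)=\int\tilde q^2\psi^2 .
\end{gather*}
Therefore
$$
\int\chi L\chi=\int\Big(\frac52q''-8(q-e)\tilde q+4\tilde q^2\Big)\psi^2 .
$$
The left side of \eqref{cond} is thus $\int\big(\frac43q''-\frac73q^2-\frac43eq+\text{const}\big)\psi^2$. This proves \eqref{ident}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof1}

\subsection{Finite-gap potentials}
Let $q$ be real, smooth and $2\pi$-periodic, and suppose that $\cL=D^2+q$ has only finitely many open gaps. We use three classical facts. The first two follow from the formulas of Its and Matveev \cite{IM} for the potential and the Baker--Akhiezer function, with the quasimomentum $z$ as the parameter at infinity; see also \cite[Chapter 1]{GH}.
\begin{itemize}
\item[(a)] One has $q=\text{const}-2(\log\vartheta)''$, where $\vartheta$ is entire, has order at most two and has no real zeros. For every $e\in\C$, all solutions of $\cL\psi=e\psi$ are meromorphic in $\C$.
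\item[(b)] There is an even function $e(z)=z^2+O(1)$, holomorphic for $|z|>z_0$, and there are solutions $\psi(x,z)=\exp(izx)h(x,z)$ of $\cL\psi=e(z)\psi$. Here $h$ is $2\pi$-periodic in $x$, the product $\vartheta h$ is holomorphic for $x\in\C$ and $z_0<|z|\le\infty$, and $h(x,\infty)=1$. For large $n$, the $n$-th double eigenvalue is $e(n/2)$.
\end{itemize}
The third is the criterion of Duistermaat and Gr\"unbaum \cite[Proposition 3.3]{DG} for all solutions to be meromorphic.
\begin{itemize}
\item[(c)] At a pole $x_*$ of $q$, with $t=x-x_*$, one has $q=mt^{-2}+q_0+O(t^2)$, where $m=l(l+1)$ for an integer $l\ge1$.
\end{itemize}

\begin{proposition}\label{rigid}
If $\al=2$ and $b_n\equiv0$ for all large $n$, then $V'''+VV'=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{gap}, the facts (a)--(c) apply to $q=-V/6$. We have
$$
(\psi\,\p_z\psi'-\psi'\p_z\psi)'=-e'(z)\psi^2 .
$$
At $z=n/2$ the bracket is $2\pi$-periodic, so $\int\psi(x,n/2)^2dx=0$. By \eqref{ident}, for all large $n$,
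\begin{equation}\label{vanish}
\int G(x,n/2)\,\psi(x,n/2)^2\,dx=0,\qquad G(x,z):=4q''-7q^2-4e(z)q .
\end{equation}

{\it Step 1: $G\psi^2$ has no residues in the upper half-plane.} Let $x_1,x_2,\dots$ be the poles of $q$ with $\Im x_j>0$ and $0\le\Re x_j<2\pi$. By (b), each function
$$
r_j(z)=\exp(-2izx_j)\,\Res_{x=x_j}G(x,z)\psi(x,z)^2
$$
is meromorphic at $z=\infty$. The integrand in \eqref{vanish} is periodic. Moving the contour to a line $\Im x=Y$ that contains no pole gives
$$
\sum_{\Im x_j<Y}\exp(inx_j)\,r_j(n/2)=O(n^2\exp(-nY)).
$$
Suppose that some $r_j\not\equiv0$, and take $Y>\Im x_j$. Among the poles with $r_j\not\equiv0$, keep those with the smallest imaginary part. Among these, keep the ones for which $r_j$ has the highest order of growth at infinity, and let $c_j\ne0$ be the leading coefficients. Then
$$
\sum_jc_j\exp(in\Re x_j)\to0\qquad\text{as }n\to\infty .
$$
The numbers $\Re x_j$ in this finite sum are distinct modulo $2\pi$. So the mean square of the sum over $n$ tends to $\sum|c_j|^2>0$, a contradiction. Hence $r_j\equiv0$ for all $j$.

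{\it Step 2: the form of the poles.} Fix one of the poles $x_j$ and use the notation of (c). The equation $\cL\psi=e\psi$ has the local solutions
$$
\phi_1=t^{-l}\Big(1+\frac{q_0-e}{2-4l}t^2+O(t^3)\Big),\qquad
\phi_2=t^{l+1}\Big(1+\frac{q_0-e}{4l+6}t^2+O(t^3)\Big).
$$
Consequently
\begin{equation}\label{local}
\begin{gathered}
\phi_1\phi_2=t+\frac{2(e-q_0)}{4m-3}\,t^3+O(t^4),\\
G=\frac{m(24-7m)}{t^4}-\frac{m(14q_0+4e)}{t^2}+O(1).
\end{gathered}
\end{equation}
In particular $G\phi_2^2$ is regular. Write $\psi(\cdot,\pm z)=A_\pm\phi_1+B_\pm\phi_2$. These two solutions are independent for large $z$, so $A_+B_--A_-B_+\ne0$. The coefficient $A_+(z)=A_-(-z)$ is holomorphic, and it is not identically zero by this independence. Step 1 gives
$$
A_\pm\big(A_\pm\Res G\phi_1^2+2B_\pm\Res G\phi_1\phi_2\big)=0 .
$$
It follows that $\Res G\phi_1\phi_2=0$ for infinitely many values of $e$. By \eqref{local}, this means
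$$
\frac{2(24-7m)}{4m-3}\,(e-q_0)=14q_0+4e .
$$
The coefficient of $e$ gives $m=2$. The constant term then gives $q_0=0$. Thus $q=2t^{-2}+O(t^2)$ at every pole in the upper half-plane. Since $q$ is real, the same holds in the lower half-plane.

{\it Step 3.} By Step 2, the function $q''-3q^2$ is entire. By (a), it is a polynomial in the quotients $\vartheta^{(i)}/\vartheta$. The lemma on the logarithmic derivative for functions of finite order \cite{Hay} shows that its Nevanlinna characteristic is $O(\log r)$. Hence it is a polynomial, and being periodic it is constant. With $q=-V/6$, this is the equation $V'''+VV'=0$.
\end{proof}

\subsection{Conclusion of the proof}
(i) Here $V$ is a nonconstant affine function of $\vp$. By \eqref{profile} it satisfies $V'''+VV'=0$. Thus $V$ is a stationary cnoidal wave of the KP-II equation $(u_t+u_{xxx}+uu_x)_x+u_{yy}=0$, and \eqref{evp} is the linearization of that equation at $V$. By \cite{HLP}, cnoidal waves of KP-II are spectrally stable with respect to bounded two-dimensional perturbations.

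(ii) We claim that $b_n\not\equiv0$ for infinitely many $n$. Suppose not.

If $\al\neq2$, then $V$ is constant by Proposition \ref{not2}. So $f$ is affine on the range of $\vp$, which is excluded.

If $\al=2$, then both $V'$ and $\vp'$ solve $h''+Vh=0$, by Proposition \ref{rigid} and \eqref{profile}. Both vanish at a maximum point of $\vp$, because $V'=f''(\vp)\vp'$. Hence $V'$ is a constant multiple of $\vp'$. So $f''$ is constant on the range of $\vp$, which is also excluded. This proves the claim.

Apply Proposition \ref{unst} to these infinitely many $n$. Any bounded range of $k$ is covered by a single $n$, and the stable wave numbers in that range lie in $Z_n$. If $k$ lies outside the countable set $\bigcup_nZ_n$, we obtain unstable eigenvalues with $|\Im\la|\asymp n^{\al+1}$ for infinitely many $n$. \qed

\section{Proof of Theorem \ref{nonlin}}\label{sec:proof2}

We use Grenier's method of approximate solutions \cite{Gr}, which Rousset and Tzvetkov \cite{RT} adapted to transverse instability.

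By the preceding proof and Proposition \ref{unst}, for $k$ outside a set of the stated kind there is an unstable mode with $\xi\in N^{-1}\Z$ for some $N$. Let $\la$ be its eigenvalue and $\si=\Re\la>0$. We work on the torus of Theorem \ref{nonlin}, in the moving frame, with functions that have zero mean in $x$ for each $y$. For $u=\vp+v$, the equation is
\begin{equation}\label{nl}
\begin{gathered}
v_t=\cA v-\p_x\big(f(\vp+v)-f(\vp)-f'(\vp)v\big),\\
\cA=\p_x(M(D)-V)-\p_x^{-1}\p_y^2 .
\end{gathered}
\end{equation}
The dispersive part is a skew-adjoint Fourier multiplier. So the classical energy method gives smooth solutions for smooth data, and they persist while their $H^3$ norm stays bounded; see \cite{IN}.

{\it The approximate solution.} On the transverse mode $e^{ijky}$, the operator $\cA$ acts as
$$
\cA_j=\p_x(M(D)-V)+j^2k^2\p_x^{-1}.
$$
This operator is elliptic, and it is a bounded perturbation of a skew-adjoint operator with compact resolvent. Its resolvent is therefore meromorphic. For smooth $h$, any $\mu\in\C$ and any integer $l\geq0$, the equation $(\p_t-\cA_j)v=t^le^{\mu t}h$ has the solution
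$$
v=l!\,\Res_{z=\mu}\frac{e^{zt}(z-\cA_j)^{-1}h}{(z-\mu)^{l+1}} .
$$
This is $e^{\mu t}$ times a polynomial in $t$ with smooth coefficients.

Start from $v_1=2\Re(e^{\la t+iky}w')$, and expand the nonlinearity in \eqref{nl} by Taylor's formula. Solving order by order, we obtain real functions $v_2,v_3,\dots$. Each $v_r$ is a finite sum of terms
$$
t^le^{(a\la+b\bar\la)t+i(a-b)ky}h(x),\qquad a+b=r,\quad a,b\ge0 .
$$
For $J\geq2$, the sum $U=v_1+\dots+v_J$ solves \eqref{nl} with an error $O(e^{J\si t})$ as $t\to-\infty$, and $U-v_1=O(e^{3\si t/2})$. Both bounds hold in every Sobolev norm.

{\it The exact solution.} For $t_1<0$, let $v$ solve \eqref{nl} with $v(t_1)=U(t_1)$, and put $R=v-U$. As long as $t\le0$, $\|R\|_{H^3}\le1$ and $\|U\|_{W^{4,\infty}}\le1$, the usual commutator estimates give
$$
\frac d{dt}\|R\|_{H^3}\le C_*\|R\|_{H^3}+C_Je^{J\si t}.
$$
Here $C_*$ depends only on $f$, $\vp$ and the torus. Fix $J\geq 2$ with $J\si>C_*$. By Gronwall's inequality and continuity, there is $t_0<0$ such that, for every $t_1<t_0$, the solution exists on $[t_1,t_0]$ and satisfies $\|R(t)\|_{H^3}\le Ce^{J\si t}$ there. Neither $t_0$ nor $C$ depends on $t_1$.

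The function $v_1$ is orthogonal to all functions of $x$ alone, and $\|v_1(t)\|_{L^2}=c_1e^{\si t}$ with $c_1>0$. After decreasing $t_0$ if necessary,
$$
\inf_{h=h(x)}\|\vp+v(t_0)-h\|_{L^2}\ge c_1e^{\si t_0}-Ce^{3\si t_0/2}=:\eta>0 .
$$
On the other hand, $\|v(t_1)\|_{H^s}\le C_se^{\si t_1}$. Choose $t_1$ so that this is at most $\ve$, shift the time origin to $t_1$, and put $T=t_0-t_1$. \qed

\section{Perturbations with the period of the wave}\label{sec:same}

The instabilities in \cite{HSS} occur for perturbations with the same period as the wave. In the generality of Theorem \ref{main}, this class of perturbations is too small.

\begin{proposition}
For $M(\xi)=\xi^2$, there are a smooth $f$ and a periodic wave $\vp$ that fall under case (ii) of Theorem \ref{main}, but have no unstable mode with $\xi=0$ for any $k>0$.
\end{proposition}

\begin{proof}
Let $A$ be the first Dirichlet eigenvalue of $-\p_x^2-\cos x$ on $(0,\pi)$, and put $V=A+\cos x$. The eigenfunction $h$ extends to an odd $2\pi$-periodic solution of $h''+Vh=0$. Its zeros are simple and lie at the multiples of $\pi$.

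Let $\vp=\int_0^xh$. This is a smooth function of $\cos x$, and its derivative $-h/\sin x$ with respect to $\cos x$ does not vanish on $[-1,1]$. Hence $V=f'(\vp)$ for some smooth $f$, and $\vp$ is a periodic wave with $c=0$. Since $V'''+VV'\not\equiv0$, the function $f$ is not a polynomial of degree at most two on the range of $\vp$.

For $\xi=0$, the system \eqref{four} is tridiagonal and $\xi_0=0$. So it splits into the blocks $j>0$, $j=0$ and $j<0$. The middle block gives $w_0=0$. Let $w_\pm$ be the parts of $w$ with positive and negative frequencies. The imaginary part of $\langle\cT w_\pm,w_\pm\rangle=0$ is
$$
\Im\Omega\,\langle Dw_\pm,w_\pm\rangle=0 .
$$
Since $D$ has a definite sign on each block, $\Omega$ is real whenever $w\ne0$.
\end{proof}

\end{document}
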